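\documentclass{article}
\usepackage{latexsym,array,amsthm,amssymb,amsfonts,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\lam}{\lambda}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\pf}{\noindent{\em Proof: }}
\def\qed{\hfill $\Box$ \vskip .15 in}

\numberwithin{equation}{section}


\begin{document}

\title{\bf Nonexistence Results for Steiner Systems\\ and Designs with Few Blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fisher's inequality forces a Steiner system $S(t,k,v)$ to have $v$ at least of order $k^2$, and this order is attained for $t=2,3$. We show that the exponent $2$ is wrong for every $t\ge4$, and that the correct exponent tends to infinity with $t$: once $k$ is large, $v>k^{2+1/40}$ and $v>k^{\log t-\log\log t-9}$. More generally, a $t$-design with large $k$ and $2k\le v\le k^C$ has index at least $k^{\kappa t-1}$, where $\kappa>0$ depends only on $C$. For large $t$, this raises the exponent $t/2$ in the Ray-Chaudhuri--Wilson bound for all block sizes up to $v^{1/2+c}$. For unrestricted block size and $s\ge6$, we strengthen the nonexistence of tight $2s$-designs to the bound $b\ge\binom vs+v^{s-1-\eta-o(1)}$, where $\eta=1/(2\lfloor s/2\rfloor-2)$.\\
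\\
MSC Primary 05B05; Secondary 51E10, 11D45, 33C45
\end{abstract}

\section{Introduction}

Fix integers $v>k\ge t\ge1$ and $\lam\ge1$. A $t$-$(v,k,\lam)$ \emph{design} consists of $v$ \emph{points} and a list of $k$-sets of points, called \emph{blocks}, which covers every $t$-set of points exactly $\lam$ times. Blocks may be repeated. We call $t$ the \emph{strength} and $\lam$ the \emph{index}; a design of index one is a \emph{Steiner system} $S(t,k,v)$. The number of blocks is $b=\lam\binom vt/\binom kt\ge\lam(v/k)^t$.

Ray-Chaudhuri and Wilson \cite{RW} proved that a $2s$-design with $v\ge k+s$ has $b\ge\binom vs$. Designs with equality are called \emph{tight}, and for $s\ge2$ they are now classified. The case $s=2$ is due to Enomoto, Ito and Noda \cite{EIN} and Bremner \cite{Bremner}, and $s=3$ to Peterson \cite{Peterson}. Bannai \cite{B} proved finiteness for each $s\ge5$, and Dukes and Short-Gershman \cite{DS} made his method explicit and settled $5\le s\le9$. Xiang \cite{X4,X} did all remaining cases. Apart from the trivial ones with $v=k+s$, the only examples are the Witt system $S(4,7,23)$ and its complement.

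For every other design, the classification improves the bound by one block. It does not say whether the bound is anywhere near the truth. For Steiner systems, this amounts to asking how large the blocks can be. Fisher's inequality for a derived $2$-design gives
\begin{equation}\label{fisher}
v-t+1\ge(k-t+1)(k-t+2)
\end{equation}
for $t\ge2$; see \cite{Cameron}. The bound of \cite{RW} also gives no more than order $k^2$, for any fixed $t$. Projective planes and inversive planes attain this order when $t=2$ and $t=3$. For every $t$, there are packings which cover almost all $t$-sets whenever $k=o(\sqrt v)$, by Kuzjurin \cite{Kuz}, while Keevash's existence theorem \cite{Keevash} concerns fixed $k$. We know of no previous improvement of the exponent $2$ for any $t$.

Our main tool is the oldest necessary condition in the subject, which comes from counting the blocks through $t-i$ points.

\begin{prop}\label{div}
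If a $t$-$(v,k,\lam)$ design exists, then $\binom{k-t+i}{i}$ divides $\lam\binom{v-t+i}{i}$ for $1\le i\le t$.
\end{prop}

We show that these conditions hide much stronger inequalities than (\ref{fisher}). In each of the following statements the strength is fixed, and logarithms are natural.
\begin{itemize}
\item For $t\ge4$ and large $k$, every $S(t,k,v)$ has $v>k^{2+1/40}$ and $v>k^{\log t-\log\log t-9}$ (Theorem~\ref{steiner}). So the planes have no infinite family of analogues, with $v=O(k^2)$, in any strength above three. Moreover, no fixed power of $k$ is enough for all strengths.
\item For large $k$, every $t$-design with $2k\le v\le k^C$ has $\lam\ge k^{\kappa t-1}$, where $\kappa=\kappa(C)>0$ (Theorem~\ref{index}). Consequently there is an absolute $c>0$ such that $b\ge v^{(1/2+c)t}$ whenever $k\le v^{1/2+c}$, provided $t$ and then $v$ are large (Corollary~\ref{power}).
\end{itemize}
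For still larger blocks we return to the Hermite polynomials of \cite{B,DS}, and obtain a second term in the Ray-Chaudhuri--Wilson bound.
\begin{itemize}
\item For $s\ge6$, every $2s$-design with $2s\le k\le v-2s$ has $b\ge\binom vs+v^{s-1-\eta-o(1)}$, where $\eta=1/(2\lfloor s/2\rfloor-2)$ (Theorem~\ref{gap}).
\end{itemize}

The principle of constructing a nonzero integer which is too small goes back to Runge \cite{Runge}, and Xiang \cite{X} applied it to tight designs with an explicit auxiliary function. Divisibility between values of polynomials in two variables, and related bounds on greatest common divisors, are studied in \cite{CZ,GP}. Divisibility between two products of consecutive integers was considered by Erd\H{o}s and Straus \cite{ES}. What drives our argument is that the conditions in Proposition~\ref{div} form a triangle, whose rows contribute the terms of the harmonic series.

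The paper is organized as follows. Section 2 turns Proposition~\ref{div} into an inequality of this kind. Section 3 applies it to Steiner systems, and Section 4 to designs of larger index. Section 5, which can be read on its own, treats arbitrary block sizes.

\section{Divisibility conditions and Runge's method}

\subsection{Notation}

Fix $t$, and put $x=k-t$ and $y=v-t$. Proposition~\ref{div} becomes
\begin{equation}\label{rows}
(x+1)\cdots(x+i)\ \big|\ \lam\,(y+1)\cdots(y+i),\qquad 1\le i\le t.
\end{equation}
For $1\le j\le i\le t$, define the \emph{grid point} $P_{ij}=(-i,-j)$ and the integer
$$G_{ij}=\gcd(x+i,\,y+j).$$
The $i$ grid points with first coordinate $-i$ form \emph{row} $i$. Two of the integers $G_{ij}$ belonging to different grid points have greatest common divisor at most $t$, since it divides the differences of the coordinates. We combine this with the following fact, which is checked one prime at a time:
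\begin{equation}\label{lcm}
\text{if each of $c_1,\dots,c_n$ divides $A$, then $\prod_r c_r$ divides $A\prod_{r<r'}\gcd(c_r,c_{r'})$.}
\end{equation}

It is convenient to work with limits. A \emph{family} is an infinite sequence of triples $(v,k,\lam)$ satisfying (\ref{rows}), with $v>k\to\infty$, for which the limits
$$D=\lim\frac{\log y}{\log x},\qquad \Lambda=\lim\frac{\log\lam}{\log x},\qquad g_{ij}=\lim\frac{\log G_{ij}}{\log x}$$
exist and are finite, and for which one of the following holds.
\begin{itemize}
\item No nonzero polynomial in $\Q[X,Y]$ vanishes at $(x,y)$ for infinitely many terms. We then call the family \emph{generic}.
\item All the points $(x,y)$ lie on one curve $F=0$, where $F\in\Q[X,Y]$ is irreducible. Having infinitely many rational zeros, $F$ is then absolutely irreducible.
\end{itemize}
Any sequence of designs of strength $t$, in which $k\to\infty$ and $v,\lam$ are bounded by a fixed power of $k$, has a subsequence whose parameters form a family. Note that $D\ge1$. Put $\mu_i=\sum_{j\le i}g_{ij}$.

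\begin{lemma}\label{mass}
In any family, $\mu_i\le1$ for each $i$, and $\sum_{i=1}^t(1-\mu_i)\le\Lambda$.
\end{lemma}
\pf
The first claim is (\ref{lcm}) with $A=x+i$. For the second, let $q_i$ be the denominator of $(y+1)\cdots(y+i)/(x+i)$ in lowest terms. Then $x+i\le q_i\prod_jG_{ij}$, and $q_i$ divides $\lam$ by (\ref{rows}). Since $q_i$ divides $x+i$, the $q_i$ have pairwise greatest common divisors at most $t$. So (\ref{lcm}) gives $\prod_iq_i=O(\lam)$. Take logarithms and pass to the limit.
\qed

\subsection{Generic families}

\begin{prop}\label{generic}
In a generic family, $\sum_{i,j}g_{ij}^2\le D$.
\end{prop}
\pf
Let $\Sigma=\sum g_{ij}^2$ and suppose $\Sigma>D$. Choose $\theta$ with $D/\Sigma<\theta<\sqrt{D/\Sigma}$. For a large integer $n$, put $n_{ij}=\lfloor\theta ng_{ij}\rfloor$.

There are at least $Dn^2/2$ monomials $X^aY^{a'}$ with $a+Da'\le Dn$. Requiring a combination of them to vanish to order at least $n_{ij}$ at every $P_{ij}$ imposes
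$$\sum_{i,j}\binom{n_{ij}+1}{2}=\tfrac12\theta^2\Sigma n^2+O(n)$$
linear conditions. For large $n$ this is less than $Dn^2/2$, so there is a nonzero solution $f\in\Z[X,Y]$.

Keep $n$ and $f$ fixed. The expansion of $f$ in powers of $X+i$ and $Y+j$ has integer coefficients and no terms of degree below $n_{ij}$. Hence $G_{ij}^{n_{ij}}$ divides $f(x,y)$. As the family is generic, $f(x,y)\ne0$ for all but finitely many terms, and (\ref{lcm}) gives
$$\prod_{i,j}G_{ij}^{n_{ij}}=O(|f(x,y)|)\le x^{Dn+o(1)}.$$
Thus $\sum g_{ij}n_{ij}\le Dn$. Dividing by $n$ and letting $n\to\infty$ yields $\theta\Sigma\le D$, a contradiction.
\qed

\subsection{Families on a curve}

The conclusion of Proposition~\ref{generic} can fail on a curve. For example, the parabola $Y=\frac12(X+1)(X+4)-1$ passes through a grid point in each of the first four rows. To handle such cases we use three classical results. The height of a fraction $p/q$ in lowest terms is $h(p/q)=\log\max\{|p|,|q|\}$.

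\begin{thm}\label{classical}
Let $F\in\Q[X,Y]$ be absolutely irreducible, of degree $N\ge1$ in $X$ and $d\ge1$ in $Y$, with infinitely many integer zeros.
\begin{enumerate}
\item[{\rm (i)}] {\rm (\cite{Runge,Walsh})} After multiplication by a constant,
$$F=Y^d+a_1(X)Y^{d-1}+\dots+a_d(X),\qquad \deg a_r\le rN/d.$$
The sum of the terms $X^aY^{d-r}$ of $F$ with $a=rN/d$ is a constant times a power of an irreducible polynomial over $\Q$.
\item[{\rm (ii)}] {\rm (\cite{Siegel})} The curve $F=0$ has at most two places at infinity.
\item[{\rm (iii)}] {\rm (\cite[Proposition B.3.5]{HS})} If $\varphi$ is a rational function on the curve, defined over $\Q$, then $h(\varphi(x,y))/h(x)\to(\deg\varphi)/d$ as $h(x)\to\infty$ through rational points $(x,y)$ of the curve.
\end{enumerate}
\end{thm}

For a family on a curve we always take $F$, $N$ and $d$ as in (i). Let $m_{ij}$ be the multiplicity of the curve at $P_{ij}$, which is zero if the curve misses this point.

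\begin{prop}\label{curve}
For a family on a curve, $D=N/d$, the total degree of $F$ is $N$, and $g_{ij}=m_{ij}/d$. Furthermore,
\begin{equation}\label{disc}
\sum_{i,j}m_{ij}(m_{ij}-1)\le N(d-1).
\end{equation}
\end{prop}
\pf
The function $Y$ has degree $N$ on the curve, so $D=N/d$ by Theorem~\ref{classical}~(iii). In particular $N\ge d$, and (i) shows that the total degree is $N$. The function $(Y+j)/(X+i)$ is projection from $P_{ij}$, and so has degree $N-m_{ij}$. Its value at $(x,y)$ has height $(D-g_{ij}+o(1))\log x$. By (iii) again, $g_{ij}=m_{ij}/d$.

The resultant of $F$ and $\partial F/\partial Y$ with respect to $Y$ is a nonzero polynomial in $X$. Up to sign, it is the product of the $d(d-1)$ differences of the roots of $F(X,\cdot)$. By (i), these roots are $O(|X|^D)$ for large $|X|$, so the resultant has degree at most $Dd(d-1)=N(d-1)$. Since $F$ is monic in $Y$, the order of the resultant at $X=-i$ is the sum of the intersection numbers of $F$ and $\partial F/\partial Y$ along the line $X=-i$. The intersection number at $P_{ij}$ is at least $m_{ij}(m_{ij}-1)$, and (\ref{disc}) follows.
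\qed

We can now treat both kinds of family together, by putting $d=\infty$ in the generic case.

\begin{prop}\label{key}
For any family and any integer $L$ with $1\le L\le t$,
\begin{equation}\label{key1}
\sum_{i=1}^L\left(\frac{\mu_i^2}{i}-\frac{\mu_i}{d}\right)\le D\left(1-\frac1d\right).
\end{equation}
In particular, if $L=\min\{d,t\}$, then
\begin{equation}\label{key2}
\sum_{i=1}^L\frac{\mu_i^2}{i}\le D+1.
\end{equation}
\end{prop}
\pf
Row $i$ has $i$ points, so $\sum_jg_{ij}^2\ge\mu_i^2/i$ by the Cauchy--Schwarz inequality. In the generic case, apply Proposition~\ref{generic}. Otherwise, discard the rows beyond $L$ from (\ref{disc}) and divide by $d^2$. For (\ref{key2}), use $\mu_i\le1$.
\qed

\section{The case $\lam=1$}

Throughout this section, $t\ge4$ and we consider a family of Steiner systems. Here $\Lambda=0$, so $\mu_i=1$ for all $i$ by Lemma~\ref{mass}. Also (\ref{fisher}) gives $y\ge x^2$, whence $D\ge2$. If the family is generic, then (\ref{key1}) already gives
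\begin{equation}\label{harmonic}
D\ge1+\tfrac12+\dots+\tfrac1t.
\end{equation}
If it lies on a curve, then $\sum_jm_{ij}=d$ in each row. The monic polynomial $F(-i,Y)$ has degree $d$ and vanishes at $Y=-j$ to order at least $m_{ij}$. Therefore
\begin{equation}\label{split}
F(-i,Y)=\prod_{j=1}^i(Y+j)^{m_{ij}},\qquad 1\le i\le t.
\end{equation}

\subsection{Estimates for large $t$}

\begin{prop}\label{larget}
Every family of Steiner systems has $D>\log t-\log\log t-9$.
\end{prop}
\pf
By (\ref{harmonic}), we may assume that the family lies on a curve. We first claim that
\begin{equation}\label{Nlarge}
N\ge\tfrac14t^{1-1/D}.
\end{equation}
This is clear if $N\ge t$, so let $N<t$. The polynomial $a_d(X)=F(X,0)$ has degree exactly $N$. By (\ref{split}), its values at $-1,\dots,-t$ are integers between $1$ and $t^d$. Its $N$th difference with step $1$ is therefore a nonzero integer. Let $e=\lfloor(t-1)/N\rfloor$, so that $e\ge t/(2N)$. The $N$th difference with step $e$ is $e^N$ times as large, and it can be computed from the same values. Hence $e^N\le2^Nt^d$, or $e\le2t^{1/D}$. This proves (\ref{Nlarge}).

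It follows that $L=\min\{d,t\}\ge t^{1-1/D}/(4D)$, and (\ref{key2}) gives
$$\left(1-\tfrac1D\right)\log t\le D+1+\log(4D).$$
Since $D\ge2$, the left side is at least $\frac12\log t$ and the right side is at most $3D$. So $(\log t)/D\le6$. Substituting this back, we get $D\ge\log t-7-\log(4D)$. The result follows when $D\le\log t$, and is trivial otherwise.
\qed

\subsection{The first four rows}

The sum in (\ref{harmonic}) first exceeds $2$ when $t=4$. We must still exclude curves like the parabola of Section 2.3, and for this we need the constant in (\ref{fisher}).

\begin{lemma}\label{not2}
No family of Steiner systems with $t\ge4$ has $D=2$.
\end{lemma}
\pf
Such a family lies on a curve with $N=2d$, by (\ref{harmonic}). Write the sum of terms in Theorem~\ref{classical}~(i) as $\prod_{r=1}^d(Y-\gamma_rX^2)$. Distinct values of $\gamma_r$ arise from distinct places at infinity, so there are at most two of them by (ii). By (i), they are conjugate over $\Q$ and occur equally often. Along the family $y/x^2$ is bounded, and any of its limit points is one of the $\gamma_r$. This value is real, and it is at least $1$ because $y\ge x^2$. Hence all the $\gamma_r$ are real, and
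\begin{equation}\label{big}
\sum_{r=1}^d\gamma_r^2\ge d/2.
\end{equation}

Now write $F=\sum_{r=0}^dc_r(X)(Y+1)^{d-r}$, where $c_0=1$ and $\deg c_r\le2r$. The curve has multiplicity $d$ at $P_{11}$, so $(X+1)^r$ divides $c_r$. If $Y_1,\dots,Y_d$ are the roots of $F(X,\cdot)$, then the quantities $\rho_r=(Y_r+1)/(X+1)$ are the roots of a monic polynomial whose $r$th coefficient is a polynomial in $X$ of degree at most $r$. Consequently
$$S(X)=\sum_{r=1}^d\left(\rho_r-\tfrac12\right)^2$$
is a polynomial of degree at most two, in which the coefficient of $X^2$ is $\sum\gamma_r^2$.

At $X=-i$, for $i=2,3,4$, equation (\ref{split}) shows that each $\rho_r$ has the form $(j-1)/(i-1)$ and so lies in $[0,1]$. Thus $0\le S(-i)\le d/4$, and
$$2\sum_{r=1}^d\gamma_r^2=S(-2)-2S(-3)+S(-4)\le d/2.$$
This contradicts (\ref{big}).
\qed

\begin{thm}\label{steiner}
For each $t\ge4$ there is a $k_0$ such that every Steiner system $S(t,k,v)$ with $v>k\ge k_0$ satisfies
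$$v>k^{2+1/40}\qquad\text{and}\qquad v>k^{\log t-\log\log t-9}.$$
\end{thm}
\pf
If either inequality fails for arbitrarily large $k$, we obtain a family in which $D$ is at most the corresponding exponent. Proposition~\ref{larget} rules this out for the second inequality. For the first, Lemma~\ref{not2} gives $D>2$. If $d\le39$, then $D=N/d\ge2+\frac1{39}$. If $40\le d\le\infty$, then (\ref{key1}) with $L=4$ gives
$$D\ge\frac{25}{12}-\frac{23}{12(d-1)}\ge2+\frac4{117}.$$
In both cases $D>2+\frac1{40}$.
\qed

In particular, for each $t\ge4$ and each constant $A$, only finitely many Steiner systems $S(t,k,v)$ have $k<v\le Ak^2$.

\section{The case of general $\lam$}

When $\lam$ is large, a curve need not satisfy (\ref{split}), and we need another reason for $d$ to be large. The reason is that a curve of small degree, other than a line, contains few grid points.

\subsection{Counting grid points}

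The next lemma is a crude relative of the estimates of Jarn\'{\i}k \cite{Jarnik} and Bombieri and Pila \cite{BP}. It is useful here because of its dependence on the degree.

\begin{lemma}\label{lattice}
Let $F\in\Q[X,Y]$ be absolutely irreducible of total degree $N\ge2$, and let $R$ be a positive integer. Then $F$ has at most $8Nt/R+13N^2R^2$ zeros in $\{-t,\dots,-1\}^2$.
\end{lemma}
\pf
Cover these lattice points by square cells of side $R$, using at most $2(t/R+2)$ horizontal and vertical lines at half-integer positions. Each line meets the curve at most $N$ times, and each point lies in at most four closed cells. So the curve meets the boundaries of at most $8N(t/R+2)$ cells.

Suppose the real curve meets a cell but not its boundary. Then $\partial F/\partial Y$ vanishes at a point of the curve in this cell with largest first coordinate. By B\'ezout's theorem, this accounts for at most $N^2$ further cells.

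Select one integer zero from each cell that contains one. For every other zero $P$ to be counted, there is a nonzero $w\in\Z^2$, with entries less than $R$ in absolute value, such that $P+w$ is also a zero. The curve is not a line, so it differs from its translate by $w$, and each $w$ occurs for at most $N^2$ points $P$. The total is at most $8Nt/R+16N+N^2+4R^2N^2$, which is within the stated bound.
\qed

\subsection{Bounding the index}

\begin{thm}\label{index}
Let $C\ge1$ and put $\kappa=10^{-7}C^{-4}e^{-C}$. For each $t$ there is a $k_0$ such that every $t$-$(v,k,\lam)$ design with $k\ge k_0$ and $2k\le v\le k^C$ has
$$\lam\ge k^{\kappa t-1}.$$
\end{thm}
\pf
Otherwise there is a family with $y\ge2x$, $D\le C$ and $\Lambda+1\le\kappa t$. By Lemma~\ref{mass}, $\sum\mu_i\ge t-\Lambda>(t+1)/2$.

Suppose the family lies on a curve. A line containing it would have slope at least $2$, and so would contain at most $(t+1)/2$ grid points. This is too few, so $N\ge2$. By Lemma~\ref{lattice} and (\ref{disc}),
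$$\frac{dt}2\le\sum_{i,j}m_{ij}\le\frac{8Nt}R+13N^2R^2+\sum_{i,j}m_{ij}(m_{ij}-1)\le\frac{8Nt}R+14N^2R^2.$$
Substitute $N=Dd$ and $R=\lceil32D\rceil\le33D$. We find $t/4\le14\cdot33^2D^4d$. Hence, whether or not the family is generic,
$$L=\min\{d,t\}\ge10^{-5}D^{-4}t.$$

Let $\ell=\lfloor\Lambda\rfloor+1$, and note that $\ell\le\kappa t\le L$. From (\ref{key2}), the inequality $\mu^2\ge1-2(1-\mu)$, and Lemma~\ref{mass},
$$D+1\ge\sum_{i=\ell}^L\frac1i-\frac2\ell\sum_{i=\ell}^L(1-\mu_i)\ge\log\frac L{\Lambda+1}-2.$$
Therefore $\Lambda+1\ge10^{-5}D^{-4}e^{-D-3}t>\kappa t$, a contradiction.
\qed

\begin{cor}\label{power}
There are absolute constants $c>0$ and $t_0$ with the following property. If $t\ge t_0$ and $v$ is large in terms of $t$, then every $t$-$(v,k,\lam)$ design with $k\le v^{1/2+c}$ has $b\ge v^{(1/2+c)t}$.
\end{cor}
\pf
Take $\kappa$ from Theorem~\ref{index} with $C=3$, and let $t_0=2/\kappa$ and $c=\kappa/12$. If $k\le v^{1/3}$, then $b\ge(v/k)^t\ge v^{2t/3}$. Otherwise $\lam\ge k^{\kappa t/2}\ge v^{2ct}$, and so $b\ge\lam(v/k)^t\ge v^{(1/2+c)t}$.
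\qed

\section{The case of arbitrary block size}

We now fix $t=2s$ with $s\ge6$, and put $m=\lfloor s/2\rfloor$. The intersection numbers of a tight design are the zeros of a certain polynomial of degree $s$, as shown in \cite{Delsarte,RW}. We prove that these zeros are close to integers for any nearly tight design, and then that they cannot be very close. The corresponding question for spherical designs is studied in \cite{GN}.

\subsection{Notation}

Assume that $v$ is large and $\sqrt v\le k\le v/2$. Implied constants in $O$, $\ll$ and $\gg$ depend only on $s$, and on $\epsilon$ once it is introduced. Put
$$\beta=k(v-k)/v^{3/2}.$$
This is asymptotic to the parameter of the same name in \cite{B,DS}. We have $\frac14k^2/v\le\beta^2\le k^2/v\le k$.

For a polynomial $f$, let $\E[f]=\sum_zf(z)\binom kz\binom{v-k}{k-z}/\binom vk$. If $B_0$ is a block of a $2s$-design and $\deg f\le2s$, then counting the subsets of $B_0$ of each size shows that
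\begin{equation}\label{moments}
\sum_Bf(|B\cap B_0|)=b\,\E[f],
\end{equation}
where $B$ runs over all blocks. Write $(a)_i=a(a+1)\cdots(a+i-1)$, and define
\begin{equation}\label{Phi}
\Phi_j(z)=\sum_{i=0}^j(-1)^i\binom ji\frac{(k-j)_i\,(k-j+1)_i}{(v-2j+1)_i}\,(j-i)!\binom z{j-i}.
\end{equation}
This is the monic multiple of the polynomial $\Psi_j$ in \cite{DS}. We need the following standard facts; see \cite{Delsarte} and \cite[Section 9.5]{KLS}. The $\Phi_j$ are Hahn polynomials, orthogonal with respect to $f\mapsto\E[(k-z)f]$. Their zeros lie in $(0,k-1)$, and
\begin{equation}\label{kernel}
\E[\Phi_sf]=\Phi_s(k)f(k)\Big/\binom vs\qquad\text{whenever }\deg f\le s.
\end{equation}
They satisfy $\Phi_{j+1}=(z-a_j)\Phi_j-u_j\Phi_{j-1}$, where
\begin{align*}
a_0+\dots+a_{j-1}&=\frac{j(k-j)(k-j+1)}{v-2j+1}+\binom j2,\\
u_j&=\frac{j(k-j)(k-j+1)(v-k-j)(v-k-j+1)(v-j+1)}{(v-2j)(v-2j+1)^2(v-2j+2)}.
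\end{align*}
In particular, for $j\le s$,
\begin{equation}\label{rec}
a_j=k^2/v+O(1)\qquad\text{and}\qquad u_j=j\beta^2(1+O(1/k)).
\end{equation}
Finally, let $\Delta$ be the largest distance from a zero of $\Phi_s$ to its nearest integer.

\subsection{Rounding a zero}

Replacing a double zero by two consecutive integers is a familiar way to sharpen a linear programming bound; see for instance \cite{BDS}.

\begin{prop}\label{round}
Any $2s$-design with $\sqrt v\le k\le v/2$ has $b-\binom vs\gg v^s\beta^{-2}\Delta$.
\end{prop}
\pf
Put $M=\binom vs$. Let $\zeta=n+\tau$ be a zero of $\Phi_s$, with $n$ an integer and $0\le\tau<1$. Write $\Phi_s=(z-\zeta)Q$ and consider
$$f=(z-n)(z-n-1)Q^2=\Phi_s^2+(2\tau-1)\Phi_sQ-\tau(1-\tau)Q^2.$$
By (\ref{kernel}), $\E[f]=f(k)/M-\tau(1-\tau)W$, where $W=\E[Q^2]-Q(k)^2/M$. The same identity gives
$$(k-\zeta)W=(k-\zeta)\E[Q^2]-\E[\Phi_sQ]=\E[(k-z)Q^2].$$
Among monic polynomials of degree $s-1$, the last expression is minimized by $\Phi_{s-1}$, where it equals $u_1\cdots u_{s-1}\,k(v-k)/v$. Hence $W\gg(k^2/v)^{s-1}$.

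As $f$ is nonnegative at every integer, (\ref{moments}) gives $f(k)\le b\,\E[f]$. That is,
$$(b-M)f(k)\ge bM\,\tau(1-\tau)W.$$
Now $0<f(k)\le k^{2s}$ and $b\ge M\gg v^s$, so $b-M\gg v^{s+1}k^{-2}\tau(1-\tau)$. Choose $\zeta$ so that $\tau(1-\tau)\ge\Delta/2$.
\qed

\subsection{Hermite polynomials}

Define $H_0=1$, $H_1=z$ and $H_{j+1}=zH_j-jH_{j-1}$, so that $H_j'=jH_{j-1}$. Let $\xi_1<\dots<\xi_m$ be the positive zeros of $H_s$, and put $\xi_{-i}=-\xi_i$. Let $H^*$ be $H_s$ for even $s$ and $H_s/z$ for odd $s$. Schur \cite{Schur} proved that $H^*$ is irreducible over $\Q$. We need somewhat more.

\begin{lemma}\label{indep}
For $s\ge6$, the numbers $\xi_1,\dots,\xi_m$ are linearly independent over $\Q$.
\end{lemma}
\pf
The Galois group of $H^*$ acts on $\Q^m$ by signed permutations, transitively on the coordinates. It preserves the space $K$ of vectors $c$ with $\sum c_i\xi_i=0$.

Let $p$ be an odd prime with $p\le s<3p$. Modulo $p$ we have $H_p\equiv z^p$, and then $H_{j+p}\equiv z^pH_j$ by the recurrence. Also $H_j$ has no repeated root modulo $p$ for $j<p$, since a common root of $H_j$ and $H_{j-1}$ would be a root of $H_0$. Therefore $H^*$ is congruent to $z^{2e}$ times a separable polynomial with nonzero constant term, where
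$$e=\begin{cases}p&\text{if $s\ge2p$},\\ (p+1)/2&\text{if $s<2p$ and $s$ is even},\\ (p-1)/2&\text{if $s<2p$ and $s$ is odd}.\end{cases}$$
Up to sign, $H^*(0)$ is the product of the odd numbers up to $s$, so $p$ divides it exactly once. By Hensel's lemma, $H^*$ factors over $\Q_p$ as an even Eisenstein polynomial of degree $2e$, times a polynomial whose roots are unramified.

The inertia group is transitive on the roots of the first factor, which sum to zero, and fixes the roots of the second. Averaging a relation over this group deletes the terms from the first factor. So $K$ is closed under projection onto a set $U$ of $m-e$ coordinates, and hence under projection onto each Galois translate of $U$. The atoms of the Boolean algebra generated by these translates have a common size, which divides both $m$ and $m-e$. If $\gcd(m,e)=1$, the atoms are single coordinates, and $K=0$ because no $\xi_i$ is zero.

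It remains to choose $p$. Any $p$ with $2p+2\le s<3p$ will do. For $s\ge75$, such a prime exists by Nagura's theorem \cite{Nagura} that $(a,6a/5)$ contains a prime when $a\ge25$. The primes $3,5,7,11,13,17,23,29$ cover all smaller $s\ge7$, except those in the following table.
$$\begin{array}{c|cccccccc}
s&7&9&10&11&15&21&22&23\\ \hline
p&5&7&7&7&11&19&19&19\\
m&3&4&5&5&7&10&11&11\\
e&2&3&4&3&5&9&10&9
\end{array}$$
For $s=6$, an automorphism of order three cyclically permutes $\pm\xi_1,\pm\xi_2,\pm\xi_3$ for some choice of signs. With these signs, a nonzero invariant space $K$ contains either $(1,1,1)$ or the plane orthogonal to it. Neither is possible, as the $\xi_i$ are approximately $0.617$, $1.889$ and $3.324$.
\qed

\subsection{Bounding the zeros away from integers}

We use Schmidt's theorem \cite{Schmidt}: if $1,\theta_1,\dots,\theta_r$ are real algebraic numbers, linearly independent over $\Q$, and $\epsilon>0$, then there is a $c>0$ such that $\max_i|q\theta_i-p_i|\ge cq^{-1/r-\epsilon}$ for all integers $q\ge1$ and $p_1,\dots,p_r$.

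\begin{prop}\label{far}
Let $0<\epsilon<\frac12$. There is a $\beta_0=\beta_0(s,\epsilon)$ such that
\begin{enumerate}
\item[{\rm (i)}] if $\beta>\beta_0$, then $\Delta\gg\beta^{-1/(m-1)-\epsilon}$;
\item[{\rm (ii)}] if $\beta\le\beta_0$, then $\Delta\gg1/v$.
\end{enumerate}
\end{prop}
\pf
The zeros of $\Phi_s$ are the eigenvalues of the symmetric tridiagonal matrix $J$ with diagonal entries $a_0,\dots,a_{s-1}$ and off-diagonal entries $\sqrt{u_1},\dots,\sqrt{u_{s-1}}$. By (\ref{rec}),
$$J=(k^2/v)I+\beta J_0+A+O(1/\beta),$$
where $A$ is a bounded diagonal matrix, and $J_0$ is the tridiagonal matrix with zero diagonal and off-diagonal entries $\sqrt1,\dots,\sqrt{s-1}$. The characteristic polynomial of $J_0$ is $H_s$.

\medskip
\noindent
(i) Let $w_i$ be a unit eigenvector of $J_0$ for the simple eigenvalue $\xi_i$. For large $\beta$, first-order perturbation shows that $J$ has an eigenvalue
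$$\zeta_i=k^2/v+\beta\xi_i+w_i^TAw_i+O(1/\beta).$$
This is a form of Bannai's expansion \cite{B}. Changing the signs of alternate entries of $w_i$ gives $w_{-i}$, and does not alter $w_i^TAw_i$. Thus $\zeta_i-\zeta_{-i}=2\beta\xi_i+O(1/\beta)$. So there are integers $n_1,\dots,n_m$ with $n_i=2\beta\xi_i+O(\Delta+1/\beta)$. Then $1\le n_1\ll\beta$ and
$$|n_1\xi_i/\xi_1-n_i|\ll\Delta+1/\beta,\qquad 2\le i\le m.$$
By Lemma~\ref{indep} and Schmidt's theorem, $\Delta+1/\beta\gg\beta^{-1/(m-1)-\epsilon}$. Since $m\ge3$, the term $1/\beta$ is negligible once $\beta_0$ is large.

\medskip
\noindent
(ii) Here $k$ has order $\sqrt v$ and the zeros are bounded. Comparing $\Phi_s$ with the monic polynomial whose zeros are the nearest integers, we see that the coefficients of $(s-i)!\binom z{s-i}$ in (\ref{Phi}) are within $O(\Delta)$ of integers. Put $\alpha=(k-s)(k-s+1)/(v-2s+1)$, which has order $1$. Up to sign, the coefficients for $i=1$ and $i=2$ are
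$$s\alpha\qquad\text{and}\qquad\binom s2\alpha^2+\binom s2\alpha\,\frac{2(k-s+1)-\alpha}{v-2s+2}.$$
If the first is not an integer, it is at least $1/v$ from every integer. If it is an integer, then the second is an element of $s^{-2}\Z$ plus a positive term of order $1/k$. Either way, $\Delta\gg1/v$.
\qed

\begin{thm}\label{gap}
Let $s\ge6$, $m=\lfloor s/2\rfloor$ and $\epsilon>0$. If $v$ is large in terms of $s$ and $\epsilon$, then every $2s$-$(v,k,\lam)$ design with $2s\le k\le v-2s$ has
$$b\ge\binom vs+v^{\,s-1-\frac1{2m-2}-\epsilon}.$$
\end{thm}
\pf
We may take $\epsilon<\frac12$ and, by complementing blocks, $k\le v/2$. If $k<\sqrt v$, then $b\ge(v/k)^{2s}\ge v^s$, which is more than enough. Otherwise, combine Propositions~\ref{round} and \ref{far}. For $\beta\le\beta_0$ they give $b-\binom vs\gg v^{s-1}$. For $\beta>\beta_0$, since $\beta\le\sqrt v$, they give
$$b-\binom vs\gg v^s\beta^{-2-\frac1{m-1}-\epsilon}\ge v^{\,s-1-\frac1{2m-2}-\frac\epsilon2}.$$
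The implied constant is absorbed when $v$ is large.
\qed

We have not computed any of the thresholds on $k$ or $v$, and the one in Theorem~\ref{gap} is ineffective. Two questions are left open.
\begin{itemize}
\item
The best exponent in Theorem~\ref{steiner} is unknown. Proposition~\ref{div} alone cannot give an exponent above $t$, since (\ref{rows}) holds with $\lam=1$ and $y=x+(x+1)\cdots(x+t)$.
\item
For $k$ proportional to $v$, we do not know whether the Ray-Chaudhuri--Wilson bound can be improved by a constant factor.
\end{itemize}

\end{document}
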